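\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\wQ}{\widehat Q}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Oka Calabi--Yau manifolds]{Calabi--Yau manifolds covered by\\ elliptic curves or abelian varieties are Oka}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

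\begin{abstract}
We prove that an irreducible projective Calabi--Yau manifold of any dimension
is Oka, and holomorphically elliptic, as soon as it has one covering family of
elliptic curves or of holomorphic images of abelian varieties. This follows
from a dichotomy for all projective manifolds. Either the manifold is Oka, or
it has a nonconstant fibration which contracts all such families and whose base
defines a pseudoeffective line bundle of differential forms.

As applications, every fibred Calabi--Yau threefold and every elliptically
fibred irreducible Calabi--Yau manifold is Oka. This includes the threefolds of
more than \(99.99\%\) of the Kreuzer--Skarke polytopes. We also obtain examples
of Picard number one in arbitrarily large dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

A complex manifold \(X\) is \emph{Oka} if holomorphic maps to \(X\) from
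neighborhoods of compact convex sets in \(\C^m\) can be approximated by entire
maps \(\C^m\to X\). By the work of Grauert, Gromov and Forstneri\v c, these are
the targets for which maps from Stein spaces satisfy the Oka principle with
approximation and interpolation \cite{Gromov,ForstnericBook}. A projective
manifold is Oka if and only if it is holomorphically elliptic, that is, carries
a dominating spray \cite{Gromov,FL}. It is a basic problem to decide which
projective manifolds have this property.

The problem is now well understood when the canonical class is negative.
Xie \cite{Xie} classified the Oka complements of cubic hypersurfaces and asked
for the optimal degree range for hypersurfaces and their complements.
An, Du, Guo, Wang and Xie \cite{ADGWX} then proved that all rationally connected
manifolds are Oka, and settled the question for complements of smooth
hypersurfaces. For the hypersurfaces themselves, what remains is the
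Calabi--Yau degree, a special case of the question whether every Calabi--Yau
manifold is Oka. The answer is affirmative for K3 surfaces \cite{OAI}. Known
examples of higher dimension include the hypersurfaces of multidegree
\((2,\ldots,2)\) in products of lines and some hyperk\"ahler fourfolds
\cite{XieZhao}, as well as threefolds with an abelian fibration that has a
section \cite{Ubiquitous}.

We show that a single family of elliptic curves is enough, in every dimension.
By an \emph{irreducible Calabi--Yau manifold} we mean a simply connected
projective manifold of dimension \(n\geqslant2\) with trivial canonical bundle
which either has no holomorphic \(p\)-forms for \(0<p<n\) or is irreducible
holomorphic symplectic. Up to a finite \'etale cover, every projective manifold
with \(c_1=0\) is a product of such manifolds and an abelian variety
\cite{Beauville}. We say that \(X\) is \emph{covered by abelian varieties} if a
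general point of \(X\) lies on the image of a nonconstant holomorphic map from
an abelian variety, for instance from an elliptic curve.

\begin{theorem}\label{thm:main}
Let \(X\) be a projective manifold birational to an irreducible Calabi--Yau
manifold. If \(X\) is covered by abelian varieties, then \(X\) is Oka and
holomorphically elliptic.
\end{theorem}

In particular, such an \(X\) is dominable by \(\C^n\) at every point, and its
Kobayashi--Eisenman pseudovolume vanishes identically. The covering family may
supply only one tangent direction, and its members need not connect \(X\) by
chains. If they are the fibres of a fibration, we assume nothing about sections,
multiple fibres or flatness.

Theorem~\ref{thm:main} is a consequence of a statement about all projective
manifolds. A \emph{fibration} \(q:X\dashrightarrow Y\) is a dominant rational
map with irreducible general fibres. With \(p=\dim Y\), let
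\(L_q\subset\Omega_X^p\) be the saturated subsheaf of rank one which agrees
with \(q^*K_Y\) at the general point. It is a line bundle, since \(X\) is
smooth.

\begin{theorem}\label{thm:dichotomy}
Let \(X\) be a connected projective manifold which is not Oka. Then there is a
fibration \(q:X\dashrightarrow Y\) with \(\dim Y>0\) such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(q\) is constant on the general member of every covering family of
abelian varieties;
\item \(L_q\) is pseudoeffective.
\end{enumerate}
\end{theorem}

\medskip
\noindent\textbf{Two applications.}
\smallskip

The first application concerns fibred Calabi--Yau manifolds.

\begin{theorem}\label{thm:fibred}
The following manifolds are Oka:
\begin{enumerate}[label=\textup{(\roman*)}]
\item irreducible Calabi--Yau manifolds with a fibration whose general fibre is
birational to an elliptic curve or a K3 surface, or with a morphism whose
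general fibre is an abelian variety of positive dimension;
\item smooth projective threefolds with \(c_1=0\) which are covered by abelian
varieties, and in particular all those with a surjective morphism onto a curve
or a surface.
\end{enumerate}
\end{theorem}

Most known Calabi--Yau threefolds satisfy (ii). Genus one fibrations exist for
\(7837\) of the \(7890\) families of complete intersection threefolds in
products of projective spaces \cite{AGGL}. Up to birational equivalence, they
exist for the toric hypersurfaces of all but \(29{,}223\) of the
\(473{,}800{,}776\) reflexive polytopes of Kreuzer and Skarke \cite{HuangTaylor}.

The second application concerns the cyclic covers \(\{F=w^d\}\), which for
\(d=3\) are the starting point of \cite{Xie}. We take them in the Calabi--Yau
dimension. For \(d\geqslant6\) they have Picard number one.

\begin{theorem}\label{thm:cyclic}
Let \(d\) be a positive multiple of three. Every smooth hypersurface
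\(\{F(x)=w^d\}\subset\PP^{d-1}\) of degree \(d\) is Oka.
\end{theorem}

\medskip
\noindent\textbf{Proof strategy.}
\smallskip

We imitate the construction of the rational quotient, with arbitrarily large
discs in place of rational curves. Two holomorphic maps to \(X\), defined near
a real cube in \(\C^k\), are called linked if they are joined by such discs in
a way that survives perturbation. Since large discs do not form algebraic
families, we record only the algebraic correspondences of \(X\) along which
chains of links exist. There is a largest such correspondence, and it is the
fibre relation of a fibration \(q:X\dashrightarrow Y\). Abelian varieties
provide links, so \(q\) contracts them. If \(Y\) is a point, then \(X\) is Oka.

The main step shows that \(Y\) has no covering family of rational curves which
lift locally to \(X\). Such a curve need not have any global algebraic lift.
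We remove one point from it and cut the remaining plane into thin parallel
strips. Each strip has a holomorphic lift, for purely topological reasons.
Along the line between two strips, the two lifts have the same image in \(Y\),
so they are joined by a chain of links. Substituting Runge polynomials into
these links patches the lifts into large discs transverse to \(q\), which
contradicts maximality. The line between two strips is one more real parameter.
This is why we work over cubes of all dimensions: the output of the
construction then has the same form as its input.

If \(L_q\) is not pseudoeffective, the minimal model program and the existence
of very free curves in the smooth locus of klt Fano varieties
\cite{Xu,ChenTseng} produce locally liftable rational curves. This proves
Theorem~\ref{thm:dichotomy}. On an irreducible Calabi--Yau manifold, \(L_q\) is
never pseudoeffective when \(0<\dim Y<\dim X\).

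\medskip
\noindent\textbf{Relation with earlier work.}
\smallskip

The gluing of sprays goes back to Gromov and Forstneri\v c. The idea of
substituting polynomials into local complete directions and then gluing only
the centres is taken from \cite{OAI} and \cite[Sections~2 and~3]{ADGWX}, and we
use the local characterization of Oka manifolds from \cite{ADGWX}. Chains of
links are in the spirit of Kusakabe's description of Oka manifolds by entire
curves in mapping spaces \cite{Kusakabe}. The maximal correspondence is modelled
on the quotients of Campana and Koll\'ar--Miyaoka--Mori
\cite[Chapter~IV]{KollarBook}, and the lifting step plays the role of the
theorem of Graber, Harris and Starr \cite{GHS}. Multiple fibres are handled
through Campana's orbifold base \cite{Campana}. The closest earlier fibration
theorems are those of Buzzard and Lu \cite{BuzzardLu} on dominability of
elliptic surfaces, and of \cite{Ubiquitous} on torus fibrations with a section
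over a curve.

We do not prove that every Calabi--Yau manifold is Oka. Lang conjectured that a
variety which is not of general type is covered by images of nonconstant
\emph{rational} maps from abelian varieties \cite{Lang}.
Theorem~\ref{thm:main} shows that, for irreducible Calabi--Yau manifolds, the
version of this conjecture with holomorphic maps implies the Oka property. The
conjecture is doubtful for the general quintic threefold, where it conflicts
with the Clemens conjecture \cite{Voisin}. Our proof also needs the maps to be
holomorphic, and blowing up can destroy the Oka property in general
\cite{OkaLocus}.

\medskip
\noindent\textbf{Question.}
Is an irreducible Calabi--Yau manifold Oka if it is covered by images of
nonconstant rational maps from abelian varieties?

\medskip
\noindent\textbf{Organization of the paper.}
\smallskip

Section~\ref{sec:tools} collects the tools. Section~\ref{sec:patching} contains
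the patching construction, and Section~\ref{sec:maximal} constructs the
fibration \(q\). Sections~\ref{sec:lifting} and~\ref{sec:orbifold} lift and
produce rational curves on its base. The four theorems are proved in
Section~\ref{sec:proofs}.

\section{Sprays, cubes, and gluing}\label{sec:tools}

Throughout, \(X\) is a connected projective manifold of dimension
\(n\geqslant1\), and \(\Delta_r=\{t\in\C:|t|<r\}\).

\subsection{Two results used in the proof}

\begin{theorem}[{\cite[Theorems~1.3 and~1.9]{ADGWX}}]\label{thm:LAP}
Let \(U\subset X\) be a dense Zariski open set. Suppose that for each
\(x\in U\) there are a neighborhood \(V\) of \(x\), a number \(r>0\), and
holomorphic maps
\[
h_{j,\nu}:V\times\Delta_\nu\to X,\qquad h_{j,\nu}(y,0)=y
\qquad(1\leqslant j\leqslant n,\ \nu\gg0),
\]
which converge locally uniformly on \(V\times\Delta_r\) to maps \(h_j\) such
that the vectors \(\partial_th_j(x,0)\) form a basis of \(T_xX\). Then \(X\) is
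Oka.
\end{theorem}

\begin{theorem}[{\cite{Xu}, \cite[Corollary~6.2]{ChenTseng}}]\label{thm:free}
The smooth locus of a klt Fano variety of positive dimension contains a very
free rational curve.
\end{theorem}

\subsection{Lifting over cubes}

A \emph{cube} is a product \(Q\subset\R^k\subset\C^k\) of compact intervals,
some of which may be points. A holomorphic map on a compact set means a germ of
a holomorphic map along that set.

\begin{lemma}\label{lem:lift}
Let \(\pi:Z\to B\) be a holomorphic submersion with fibres of dimension \(d\),
and let \(b:Q\to B\) be holomorphic.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every continuous lift \(Q\to Z\) of \(b\) is a uniform limit on \(Q\) of
holomorphic lifts.
\item For every holomorphic lift \(\sigma\) there is a holomorphic map
\(F(z,v)\) on \(Q\times\{0\}\subset\C^k\times\C^d\) with \(F(z,0)=\sigma(z)\)
and \(\pi F(z,v)=b(z)\), such that \(\partial_vF(z,0)\) is an isomorphism onto
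\(\ker d\pi\). Here \(Q\) may be any compact convex set.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Pull \(Z\) back to a neighborhood \(O\) of \(Q\) in \(\R^k\). By Grauert's
theorem \cite{Grauert}, the pullback embeds real-analytically in
\(O\times\R^N\) over \(O\). The fibrewise nearest-point projection is a
real-analytic retraction from a neighborhood. Approximate the \(\R^N\)-component
of the lift by a polynomial, retract, and complexify.

(b) The graph of \(\sigma\) over a convex neighborhood of \(Q\) has a Stein
neighborhood in \(b^*Z\) \cite{Siu}. By the Oka--Grauert principle,
\(\ker d\pi\) has a frame along the graph. Extend it to vertical vector fields
by Cartan's Theorem~B, and compose their local flows.
\end{proof}

When \(B\) is a point, we call \(F\) in (b) a \emph{chart spray} over
\(\sigma\), as in \cite{ADGWX}.

By a \emph{bundle} we mean a surjective holomorphic submersion which is a
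locally trivial topological fibration. A dominant morphism of smooth varieties
is a bundle over a dense Zariski open subset of its target
\cite[Corollaire~5.1]{Verdier}. Since cubes are contractible,
Lemma~\ref{lem:lift}(a) shows that every holomorphic map from a cube to the base
of a bundle has a holomorphic lift.

\subsection{Gluing along a chain of open sets}

The next lemma is a version, with several pieces, of the gluing of centres in
\cite{OAI,ADGWX}.

\begin{lemma}\label{lem:glue}
Let a convex domain \(D'\subset\C^m\) be the union of open sets
\(\Omega_0,\ldots,\Omega_l\), with \(\Omega_i\cap\Omega_j=\varnothing\) for
\(|i-j|\geqslant2\). Let \(\mathbb B\subset\C^n\) be a ball centred at \(0\),
and let \(F_j^\mu:\Omega_j\times\mathbb B\to X\), \(\mu\geqslant1\), be
holomorphic. Suppose that \(F_{j-1}^\mu\) and \(F_j^\mu\) converge locally
uniformly on \((\Omega_{j-1}\cap\Omega_j)\times\mathbb B\), and that the two
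limits agree at \(v=0\) and have invertible \(v\)-derivatives there.

Then for each open \(D\Subset D'\) there are numbers \(\varepsilon_\mu\to0\)
and, for large \(\mu\), holomorphic maps \(G^\mu:D\to X\) with the following
property. For each \(\zeta\in D\) one has \(G^\mu(\zeta)=F_j^\mu(\zeta,v)\) for
some \(j\) with \(\zeta\in\Omega_j\) and some \(|v|\leqslant\varepsilon_\mu\).
\end{lemma}

\begin{proof}
Enlarge \(D\) to a smoothly bounded strongly convex domain, and cover
\(\overline D\) by open sets \(\Omega_j'\Subset\Omega_j\). The
\(v\)-derivatives of the two limits differ by holomorphic maps
\(\Omega_{j-1}\cap\Omega_j\to\mathrm{GL}_n(\C)\). There are no triple overlaps,
so these maps define a vector bundle on \(D'\), which is trivial by the
Oka--Grauert principle. After a linear change of \(v\) depending holomorphically
on \(\zeta\in\Omega_j\), we may therefore assume that the derivatives agree.

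For large \(\mu\), small \(v\) and \(\zeta\in\Omega'_{j-1}\cap\Omega'_j\), we
can now write
\[
F_{j-1}^\mu(\zeta,v)=F_j^\mu\bigl(\zeta,v+c_j^\mu(\zeta,v)\bigr),
\]
where \(c_j^\mu\) converges uniformly to a map which is \(O(|v|^2)\). A
partition of unity and a bounded linear solution operator for \(\bar\partial\)
on \(D\) \cite{HenkinLeiterer} give a bounded linear operator \(A\), of norm at
most \(C\), with the following property. It sends a tuple \(u=(u_j)\) of bounded
holomorphic maps \(\Omega'_{j-1}\cap\Omega'_j\cap D\to\C^n\) to bounded
holomorphic maps \((Au)_j\) on \(\Omega_j'\cap D\) with
\((Au)_j-(Au)_{j-1}=u_j\).

Choose \(r>0\) such that \(\|\partial_vc_j^\mu\|\leqslant1/(2C)\) for
\(|v|\leqslant r\) and large \(\mu\). For large \(\mu\), the map
\(u\mapsto\bigl(c_j^\mu(\cdot,(Au)_{j-1})\bigr)_j\) is a contraction of the
closed ball of radius \(r/C\). Its fixed point has norm at most
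\(2\max_j\|c_j^\mu(\cdot,0)\|\), which tends to zero. At the fixed point, the
maps \(F_j^\mu(\cdot,(Au)_j)\) agree on the overlaps.
\end{proof}

\section{The patching construction}\label{sec:patching}

\subsection{Links}

\begin{definition}\label{def:link}
Two holomorphic maps \(f,g:Q\to X\) on a cube are \emph{linked} if there are a
neighborhood \(N\) of \(Q\times\{0\}\) in \(\C^k\times\C^n\), a number
\(r\in(0,1/2)\), and holomorphic maps
\[
T_\nu:N\times\Delta_\nu\to X\qquad(\nu\geqslant2)
\]
which converge locally uniformly on \(N\times(\Delta_r\cup(1+\Delta_r))\) to a
map \(T\) such that \(T(\cdot,0)\) and \(T(\cdot,1)\) are chart sprays over
\(f\) and \(g\). We write \(f\sim g\) if \(f\) and \(g\) are joined by a finite
chain of links.
\end{definition}

The neighborhood \(N\) does not depend on \(\nu\). Every map is linked to
itself, and the substitution \(t\mapsto1-t\) reverses a link. Thus \(\sim\) is
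an equivalence relation.

\subsection{Slicings of the plane}

We shall cut the \(t\)-plane along lines which move with \(z\in Q\). Put
\[
J=[-\pi/2,\pi/2],\qquad\wQ=Q\times J.
\]
A \emph{slicing} over \(Q\) of height \(M\geqslant4\) is a family of
diffeomorphisms of \(\C\),
\[
\varphi_z(x+iy)=x+iy+\rho(z,\arctan x,y),\qquad z\in Q,
\]
whose Jacobians are bounded below by a positive constant. We require that
\(\rho\) be smooth on \(\wQ\times\R\), real-analytic on \(\wQ\times[-M,M]\),
zero for \(|y|\geqslant M+1\), and bounded in modulus by \(M/4\).

\begin{lemma}\label{lem:slicing}
Let \(b_1,\ldots,b_l:Q\to\C\) be holomorphic, with distinct values at each
point of \(Q\). For all large \(M\) there are a slicing of height \(M\) and
points \(\beta_i\), with distinct imaginary parts in \((-M,M)\), such that
\(\varphi_z(\beta_i)=b_i(z)\) on \(Q\).
\end{lemma}

\begin{proof}
Fix points \(\beta_i\) with distinct imaginary parts. Since \(Q\) is
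contractible, isotopy extension gives a smooth family of diffeomorphisms,
supported in a fixed disc, which send \(\beta_i\) to \(b_i(z)\). Write it in
the above form with a smooth function \(\rho_0\), and take \(M\) large.
Approximate \(\rho_0\) in \(C^1\) on \(\wQ\times[-M-1,M+1]\) by a polynomial.
The errors at the points \(\beta_i\) are \(C^1\)-small holomorphic functions of
\(z\); remove them by Lagrange interpolation in \(y\). Finally, multiply by a
cutoff in \(y\) which equals one near \([-M,M]\) and vanishes for
\(|y|\geqslant M+1\). The result is \(C^1\)-close to \(\rho_0\), so it defines
a slicing.
\end{proof}

For \(y\in[-M,M]\), define the compactified line at level \(y\) by
\[
\Phi_y:\wQ\to\C^k\times\PP^1,\qquad
\Phi_y(z,\xi)=\bigl(z,\tan\xi+iy+\rho(z,\xi,y)\bigr).
\]
This map is locally biholomorphic near \(\wQ\), also at \(\xi=\pm\pi/2\), where
its last component has a simple pole. Hence for \(y'\) close to \(y\) there is
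a unique holomorphic map \(\theta_{y,y'}\), close to the identity near \(\wQ\),
with
\[
\Phi_{y'}=\Phi_y\circ\theta_{y,y'}.
\]

We also need an inverse of \(\Phi_y\) on a strip of fixed width. For
\(z\in\C^k\), let \(z^\flat\) be the nearest point of \(Q\). Define continuous
real functions \(x_0,\eta\) of \((z,t)\) by
\(t=\varphi_{z^\flat}(x_0+i\eta)\), and consider the \emph{slabs}
\[
\Sigma_y(\varepsilon)
=\{(z,t):\dist(z,Q)<\varepsilon,\ |\eta(z,t)-y|<\varepsilon\}.
\]
The holomorphic function \(x+iy+\rho(z,\arctan x,y)\) of \((z,x)\) has bounded
first and second derivatives on a fixed tube around \(Q\times\R\). On
\(Q\times\R\), its \(x\)-derivative is bounded away from zero. The inverse
function theorem therefore applies with uniform constants. For small
\(\varepsilon\), the equation \(x+iy+\rho(z,\arctan x,y)=t\) has a unique
solution \(x_y(z,t)\) near \(x_0\) on \(\Sigma_y(\varepsilon)\). It is
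holomorphic, and uniformly on the slab
\begin{equation}\label{eq:expansion}
x_y=x_0+(\eta-y)\,\lambda+O\bigl(|\eta-y|^2+\dist(z,Q)\bigr).
\end{equation}
Here \(\lambda\) is the quotient \(\partial_y\varphi/\partial_x\varphi\) at
\((z^\flat,x_0+iy)\). It is bounded, and the Jacobian condition bounds
\(\Im\lambda\) below by a positive constant.

Put \(\Psi_y=(z,\arctan x_y)\), so that \(\Phi_y\circ\Psi_y=\id\). By
\eqref{eq:expansion}, \(\Psi_y\) maps \(\Sigma_y(\varepsilon)\) into any given
neighborhood of \(\wQ\) when \(\varepsilon\) is small. For \(y'\) close to
\(y\), local injectivity of \(\Phi_y\) gives
\begin{equation}\label{eq:transition}
\Psi_y=\theta_{y,y'}\circ\Psi_{y'}
\end{equation}
on a thin slab around the level \(y'\).

\subsection{Patching parallel strips}

\begin{proposition}\label{prop:patch}
Fix a slicing over \(Q\) of height \(M\). Let \(f_y:\wQ\to X\),
\(y\in[-M,M]\), and
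\[
f_\infty:Q\times\{t\in\PP^1:|t|\geqslant M/2\}\to X
\]
be holomorphic maps. Assume that
\begin{enumerate}[label=\textup{(\alph*)}]
\item for each \(y\), one has \(f_y\circ\theta_{y,y'}\sim f_{y'}\) for all
\(y'\) sufficiently close to \(y\);
\item \(f_\infty\circ\Phi_{\pm M}\sim f_{\pm M}\).
\end{enumerate}
Let \(\Lambda\subset(-M,M)\) be finite. Then there are a neighborhood \(W_0\)
of \(Q\) and holomorphic maps \(G_\nu:W_0\times\Delta_\nu\to X\) which, for each
\(y\in\Lambda\), converge to \(f_y\circ\Psi_y\) locally uniformly on a slab
around the level \(y\).
\end{proposition}

No continuity of \(f_y\) in \(y\) is assumed.

\begin{proof}
All neighborhoods are fixed in the first two steps, before \(\nu\) is chosen.

\medskip
\noindent\textbf{Step 1: the strips.}
\smallskip

Choose chart sprays \(F_y\) over \(f_y\) and \(F_\infty\) over \(f_\infty\).
The latter exists because the domain of \(f_\infty\) is convex in the
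coordinate \(1/t\). Choose \(\varepsilon_y>0\) such that
\(F_y(\Psi_y(\zeta),v)\) is defined for \(\zeta\in\Sigma_y(\varepsilon_y)\) and
\(|v|<\varepsilon_y\), with invertible \(v\)-derivative. We also require (a) and
\eqref{eq:transition} to hold for \(|y'-y|<\varepsilon_y\).

By compactness there are a partition \(-M=s_0<\cdots<s_l=M\) and points \(y_j\)
with
\[
y_j\in[s_{j-1},s_j]\subset(y_j-\varepsilon_{y_j},y_j+\varepsilon_{y_j}).
\]
Starting with small intervals centred at the points of \(\Lambda\), we arrange
that each of these points is some \(y_j\) and is interior to its interval.
Assign the spray \(F_{y_j}(\Psi_{y_j}(\zeta),v)\) to the region
\(s_{j-1}\leqslant\eta\leqslant s_j\). Assign \(F_\infty\) to the regions
\(\eta\leqslant-M\) and \(\eta\geqslant M\), where \(|t|\geqslant3M/4\).

Let \(s\) be one of the levels \(s_j\). On a thin slab around it, the two
adjacent sprays have centres \(f^-\circ\Psi_s\) and \(f^+\circ\Psi_s\), with
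\(f^-\sim f_s\sim f^+\) by (a), (b) and \eqref{eq:transition}. Choose a chain
\[
f^-=f^0,\ f^1,\ \ldots,\ f^m=f^+
\]
with \(m\geqslant1\), and links \((T^i_\kappa)_\kappa\) from \(f^{i-1}\) to
\(f^i\).

\medskip
\noindent\textbf{Step 2: the bands.}
\smallskip

Choose \(\varepsilon>0\) so small that the intervals
\([s_j-\varepsilon,s_j+\varepsilon]\) are disjoint and miss \(\Lambda\). We
also require that the two adjacent sprays have the above form on
\(\Sigma_s(\varepsilon)\). Finally, for a fixed ball \(\mathbb B\), we require
that \(\Psi_s(\Sigma_s(\varepsilon))\times\mathbb B\) lie in the domains of the
links at the level \(s\), and that their limits at \(t=0,1\) have invertible
\(v\)-derivatives there.

By \eqref{eq:expansion}, after decreasing \(\varepsilon\), there are
\(\delta>0\) and a convex neighborhood
\(W\subset\{\dist(\cdot,Q)<\varepsilon\}\) of \(Q\) such that, for \(z\in W\),
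\[
\Im x_s<-\delta\ \text{ if }-\varepsilon<\eta-s\leqslant-\varepsilon/2,
\qquad
\Im x_s>\delta\ \text{ if }\ \varepsilon/2\leqslant\eta-s<\varepsilon.
\]
Choose open intervals \(I_0<I_1<\cdots<I_m\) with disjoint closures in
\((-\delta,\delta)\). They define \emph{bands}
\[
\{\zeta\in(W\times\C)\cap\Sigma_s(\varepsilon):\Im x_s(\zeta)\in I_i\}.
\]
Each band separates \(W\times\C\) into a lower and an upper part, determined by
\(\Im x_s\) inside the slab and by \(\eta\) outside it. The bands at all the
levels \(s_j\) are thus linearly ordered.

Form an open set from each two consecutive bands and everything between them.
Add the lowest band with everything below it, and the highest band with
everything above it. These sets cover \(W\times\C\), and their only overlaps
are the bands. Each set either carries a spray from Step~1, or contains the
bands \(i-1\) and \(i\) of one level \(s\).

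\medskip
\noindent\textbf{Step 3: polynomial substitution.}
\smallskip

Fix \(\nu\), and put \(D'=W\times\Delta_{\nu+1}\). Consider a set of the second
kind, and let \(C\) be a bound for \(|x_s|\) on its intersection with \(D'\).
The closed rectangles
\[
\{|\Re x|\leqslant C,\ \Im x\in\overline{I_{i-1}}\},\qquad
\{|\Re x|\leqslant C,\ \Im x\in\overline{I_i}\}
\]
are disjoint. For each \(\mu\), Runge's theorem gives a polynomial \(\psi\)
with \(|\psi|<1/\mu\) on the first and \(|\psi-1|<1/\mu\) on the second. Choose
\(\kappa>\mu\) larger than \(\max_{|x|\leqslant C}|\psi(x)|\), and assign to
this set the map
\[
(\zeta,v)\longmapsto
T^i_\kappa\bigl(\Psi_s(\zeta),v,\psi(x_s(\zeta))\bigr).
\]
As \(\mu\to\infty\), it converges on the lower band to a chart spray over
\(f^{i-1}\circ\Psi_s\), and on the upper band to a chart spray over
\(f^i\circ\Psi_s\).

Lemma~\ref{lem:glue} now applies with \(D=W_0\times\Delta_\nu\), where
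\(W_0\Subset W\) is a fixed neighborhood of \(Q\). A thin slab around a level
\(y\in\Lambda\) meets only one set of the cover, whose spray has centre
\(f_y\circ\Psi_y\) and does not depend on \(\mu\). For large \(\mu=\mu(\nu)\),
the glued map \(G_\nu\) is within \(1/\nu\) of this centre on the part of the
slab lying in \(D\).
\end{proof}

\section{The maximal linked fibration}\label{sec:maximal}

Call an irreducible closed subvariety \(R\subset X\times X\) \emph{admissible}
if it contains the diagonal and has a smooth dense Zariski open subset
\(R^\circ\) such that \(f\sim g\) for every cube \(Q\) and every holomorphic map
\((f,g):Q\to R^\circ\). The diagonal is admissible.

\begin{remark}\label{rem:image}
Let \(\Gamma\) be a smooth irreducible variety, and let
\((a,b):\Gamma\to X\times X\) be a morphism such that
\(a\circ\gamma\sim b\circ\gamma\) for all holomorphic maps \(\gamma\) from cubes
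to \(\Gamma\). If the closure \(R\) of its image contains the diagonal, then
\(R\) is admissible. Indeed, \(\Gamma\to R\) is a bundle over a dense open set,
and holomorphic maps from cubes to that set lift to \(\Gamma\).
\end{remark}

\begin{proposition}\label{prop:maximal}
There are a fibration \(q:X\dashrightarrow Y\) and a dense Zariski open set
\(U\subset X\) on which \(q\) is defined, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If \(R'\) is admissible, then \(q(x)=q(y)\) for all
\((x,y)\in R'\cap(U\times U)\).
\item If \(f,g:Q\to U\) are holomorphic maps on a cube with
\(q\circ f=q\circ g\), then \(f\sim g\).
\end{enumerate}
\end{proposition}

\begin{proof}
Let \(R\) be admissible of maximal dimension, and let \(R'\) be any admissible
subvariety. Write \(R'_y\subset X\) for the fibre of the first projection over
\(y\). The geometric components of the generic fibre are conjugate, and the
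diagonal is a rational point of this fibre, so it lies on all of them. Hence
there is a dense open set \(V\subset X\) over which \(R'\) is flat, and such
that for \(y\in V\) every component of \(R'_y\) contains \(y\) and meets the
fibre of \(R'^\circ\).

Consider
\[
P=\{(x,y,z):(x,y)\in R,\ y\in V,\ z\in R'_y\}.
\]
By flatness, each irreducible component \(P_i\) of \(P\) dominates \(R\), and
its general fibre over \(R\) is a union of components of \(R'_y\). Thus \(P_i\)
contains \((x,y,y)\) for general \((x,y)\in R\). The closure of its image under
\((x,y,z)\mapsto(x,z)\) therefore contains \(R\). This closure is admissible by
Remark~\ref{rem:image}, applied to the smooth part of \(P_i\) where
\((x,y)\in R^\circ\) and \((y,z)\in R'^\circ\). By maximality it equals \(R\).
We have proved
\begin{equation}\label{eq:absorb}
R'_y\subset R_x\qquad\text{whenever }(x,y)\in R\text{ and }y\in V.
\end{equation}
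Taking \(y=x\) gives \(R'\subset R\).

Now take \(R'=R\) and a general point \((x,y)\in R\). Then \(R_x\) and \(R_y\)
have the same pure dimension, and \(y\) lies on only one component of \(R_x\).
Every component of \(R_y\) contains \(y\), so \eqref{eq:absorb} shows that
\(R_y\) is that component. Since \(y\) is general in \(X\), the general fibre of
\(R\) is irreducible, and \(R_y=R_x\). Let \(q\) send \(x\) to the point
\([R_x]\) of the Hilbert scheme, and let \(Y\) be the closure of its image. Then
\(q\) is constant on a general \(R_x\). Conversely, \(q(y)=q(x)\) implies
\(y\in R_y=R_x\). So \(q\) is a fibration, and \(R\) is the closure of
\(U_0\times_YU_0\) for a dense open set \(U_0\). This proves (a) for any
\(U\subset U_0\).

We may assume that \(R^\circ\) is open in \(U_0\times_YU_0\). Choose
\(U\subset U_0\) such that the first projection of \(R^\circ\) is a bundle over
\(U\), and \(q:U\to q(U)\) is a bundle with connected fibres. A holomorphic map
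\(f:Q\to U\) lifts to a holomorphic map \((f,h):Q\to R^\circ\). If \(f'\) is
uniformly close to \(f\) on \(Q\) and \(q\circ f'=q\circ f\), then \((f',h)\)
also maps \(Q\) to \(R^\circ\), so \(f'\sim h\sim f\). Thus the equivalence
classes are open in the space of holomorphic lifts of \(q\circ f\) to \(U\),
with the uniform topology on \(Q\).

Let \(f,g\) be as in (b). They are homotopic through continuous lifts, since
\(Q\) is contractible and the fibres are connected. Apply
Lemma~\ref{lem:lift}(a) to this homotopy on the cube \(Q\times[0,1]\). We obtain
a continuous path of holomorphic lifts whose endpoints are as close to \(f\) and
\(g\) as we wish. The path lies in one class, so \(f\sim g\).
\end{proof}

From now on \(q\) denotes this fibration, and \(p=\dim Y\). We are free to
replace \(Y\) by a birational model and to shrink \(U\).

A \emph{covering family of abelian varieties} is an abelian scheme
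\(\mathcal A\to S\) over a smooth irreducible variety, together with a dominant
morphism \(e:\mathcal A\to X\) which is nonconstant on the fibres. Maps from
abelian varieties to \(X\) form countably many algebraic families. Hence \(X\)
is covered by abelian varieties exactly when such a family exists.

\begin{lemma}\label{lem:abelian}
The fibration \(q\) is constant on the general member of every covering family
of abelian varieties.
\end{lemma}

\begin{proof}
Let \(\Gamma\) be the variety of triples \((a_0,a_1,\ell)\), where
\((a_0,a_1)\in\mathcal A\times_S\mathcal A\) and \(\ell\) is a linear map from
\(\C^n\) to the tangent space at this point such that both maps
\(d(e\circ\mathrm{pr}_i)\circ\ell\) are invertible. It is a nonempty open subset
of a vector bundle over \(\mathcal A\times_S\mathcal A\).

Given a holomorphic map \(Q\to\Gamma\), use a chart spray on
\(\mathcal A\times_S\mathcal A\) to extend \((a_0,a_1)(z)\) to a holomorphic map
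\((a_0,a_1)(z,v)\) with \(v\)-derivative \(\ell(z)\) at \(v=0\). On a convex
neighborhood of \(Q\times\{0\}\) we have \(a_1-a_0=\exp\alpha\) for a
holomorphic section \(\alpha\) of the pulled-back bundle of Lie algebras. The
map
\[
T(z,v,t)=e\bigl(a_0(z,v)+\exp(t\,\alpha(z,v))\bigr),\qquad t\in\C,
\]
links \(e\circ a_0\) to \(e\circ a_1\). By Remark~\ref{rem:image}, the closure
of the image of \(\mathcal A\times_S\mathcal A\) is admissible. Now apply
Proposition~\ref{prop:maximal}(a).
\end{proof}

\begin{proposition}\label{prop:point}
If \(Y\) is a point, then \(X\) is Oka.
\end{proposition}

\begin{proof}
In this case any two holomorphic maps from a cube to \(U\) are equivalent. Given
\(x\in U\), choose a holomorphic chart
\(\chi:\{z\in\C^n:|z|<2\}\to U\) with \(\chi(0)=x\). Let \(\mathbf e_j\) be a
standard basis vector. Apply Proposition~\ref{prop:patch} with
\(Q=\{0\}\subset\C^n\), \(\rho=0\), \(\Lambda=\{0\}\), and
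\[
f_y(z,\xi)=\chi(z+\xi\mathbf e_j),\qquad f_\infty(z,t)=\chi(z).
\]
We obtain maps \(G_\nu:W_0\times\Delta_\nu\to X\) which converge near \((0,0)\)
to \(\chi(z+\arctan(t)\,\mathbf e_j)\). For large \(\nu\), the maps
\(G_\nu(\cdot,0)\) have inverses \(\iota_\nu\to\chi^{-1}\) on a fixed
neighborhood of \(x\). The maps \(h_{j,\nu}(y,t)=G_\nu(\iota_\nu(y),t)\) satisfy
the hypotheses of Theorem~\ref{thm:LAP}.
\end{proof}

\section{Lifting rational curves from the base}\label{sec:lifting}

Suppose that \(p>0\). Take \(Y\) smooth and projective, and resolve \(q\) to a
morphism \(q':X'\to Y\) from a smooth projective birational model of \(X\).
Shrink \(U\) so that it is also open in \(X'\), and so that
\(U\to Y^\circ=q(U)\) is a bundle with connected fibres.

A \emph{liftable family} is a dominant morphism \(c:S\times\PP^1\to Y\), with
\(S\) smooth and irreducible of dimension \(p-1\), which has the following
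property. At a general point of every prime divisor of \(S\times\PP^1\)
dominating \(S\), the germ of \(c\) has a holomorphic lift to \(X'\) whose image
meets \(U\).

\begin{proposition}\label{prop:lifting}
There is no liftable family.
\end{proposition}

\begin{proof}
Suppose that \(c\) is one. We construct an admissible subvariety which violates
Proposition~\ref{prop:maximal}(a).

\medskip
\noindent\textbf{Step 1: a submersion over the whole family.}
\smallskip

The map \(c\) is generically finite. Let \(B^\circ\) be the open subset of
\(c^{-1}(Y^\circ)\) where it is \'etale. After shrinking \(S\), the complement
of \(B^\circ\) is a disjoint union of prime divisors \(B_i\), each finite and
\'etale over \(S\). Put \(Z^\circ=B^\circ\times_{Y^\circ}U\). Let
\(\overline Z\) be a resolution of its closure in \(S\times\PP^1\times X'\),
isomorphic over \(Z^\circ\). We have morphisms
\[
\pi:\overline Z\to S\times\PP^1,\qquad e:\overline Z\to X,
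\]
where \(\pi\) is proper and \(e\) is \'etale on \(Z^\circ\).

A local lift of \(c\) gives a local meromorphic section of \(\pi\), which is
holomorphic outside a set of codimension two. Hence some component \(E_i\) of
\(\pi^{-1}(B_i)\) dominates \(B_i\), and \(\pi\) is a submersion at its general
point. Remove from \(\overline Z\) the critical locus of \(\pi\), and all
components of \(\overline Z\setminus Z^\circ\) other than the \(E_i\). After
shrinking \(S\) again, we obtain a submersion
\[
\pi:Z\to S\times\PP^1,\qquad\pi^{-1}(B^\circ)=Z^\circ,
\]
which is a bundle over \(B^\circ\) and over each \(B_i\).
Proposition~\ref{prop:maximal}(b) gives
\begin{equation}\label{eq:lifts}
e\circ\sigma\sim e\circ\sigma'
\end{equation}
whenever \(\sigma,\sigma'\) are holomorphic lifts to \(Z\) of the same map from
a cube to \(B^\circ\).

\medskip
\noindent\textbf{Step 2: normalization of the curves.}
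\smallskip

Let \(\Gamma\) be the variety of triples \((a_0,a_1,t_\infty)\), where
\(a_0,a_1\in Z^\circ\) lie over points \((\tau,t_0),(\tau,t_1)\) with the same
\(\tau\in S\), the point \((\tau,t_\infty)\) lies in \(B^\circ\), and
\(t_0,t_1,t_\infty\) are distinct. It is smooth and irreducible, and it
dominates \(Z^\circ\times_SZ^\circ\). We claim that
\begin{equation}\label{eq:claim}
e\circ a_0\sim e\circ a_1
\end{equation}
for every holomorphic map \(Q\to\Gamma\).

Let \(m_z\) be the M\"obius map which sends \(0,1,\infty\) to
\(t_0(z),t_1(z),t_\infty(z)\). Let \(\tau(z,w')\) be a chart spray in \(S\) over
\(\tau(z)\). For \(w=(w_0,w',w'')\in\C\times\C^{p-1}\times\C^{n-p}\) near zero,
put
\[
\Theta(z,w,t)=\bigl(\tau(z,w'),\,m_z(t+w_0)\bigr)\in S\times\PP^1.
\]
We work over the cube \(Q'=Q\times\{0\}\subset\C^k\times\C^n\). Over \(Q'\), the
preimage of \(\bigcup B_i\) under \(\Theta\) consists of finitely many disjoint
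holomorphic graphs \(t=b_j(z)\), which avoid \(0,1,\infty\).

Choose a holomorphic lift \(\sigma_\infty\) of \(\Theta\) near
\(Q'\times\{\infty\}\), which is a cube in the coordinate \(1/t\). For large
\(M\), it is defined near \(Q'\times\{|t|\geqslant M/2\}\). By
Lemma~\ref{lem:slicing}, choose a slicing of height \(M\), independent of
\(w\), adapted to the functions \(b_j\) and the constants \(0,1\). Call the
levels of the \(b_j\) \emph{bad}. Denote the levels of \(0\) and \(1\) by
\(y_0\) and \(y_1\).

\medskip
\noindent\textbf{Step 3: lifting the lines and patching.}
\smallskip

For every \(y\in[-M,M]\), the map \(\Theta\circ\Phi_y\) on \(Q'\times J\) has a
holomorphic lift \(\sigma_y\) to \(Z\). If \(y\) is not bad, this map takes
values in \(B^\circ\), over which \(\pi\) is a bundle. If \(y\) is bad, the map
sends one slice \(Q'\times\{\xi_0\}\) into some \(B_i\), and the rest of the cube
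into \(B^\circ\). Lift it first on this slice, using the bundle over \(B_i\).
Lemma~\ref{lem:lift}(a) then gives a lift on a neighborhood of the slice. Extend
this lift continuously to both sides by homotopy lifting over \(B^\circ\), and
apply Lemma~\ref{lem:lift}(a) again.

Since \(\Theta\) does not involve \(w''\), we may first choose all these lifts
independent of \(w''\). For \(y=y_0,y_1\), we then use Lemma~\ref{lem:lift}(b)
to make \(\partial_{w''}\sigma_y\) an isomorphism onto \(\ker d\pi\).

Put \(f_y=e\circ\sigma_y\) and \(f_\infty=e\circ\sigma_\infty\). If \(y'\ne y\)
is close to \(y\), then \(y'\) is not bad, and both
\(\sigma_y\circ\theta_{y,y'}\) and \(\sigma_{y'}\) lift
\(\Theta\circ\Phi_{y'}\). Thus \eqref{eq:lifts} gives hypothesis (a) of
Proposition~\ref{prop:patch}. It gives (b) in the same way. With
\(\Lambda=\{y_0,y_1\}\), we obtain maps \(G_\nu(z,w,t)\) on
\(W_0\times\Delta_\nu\). For \(i=0,1\), they converge near \(Q'\times\{i\}\) to
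\(e\circ\widetilde\sigma_i\), where
\(\widetilde\sigma_i=\sigma_{y_i}\circ\Psi_{y_i}\) is a lift of \(\Theta\).

The derivative of \(\Theta\) in \((w_0,w')\) is invertible, and the derivative
of \(\widetilde\sigma_i\) in \(w''\) spans \(\ker d\pi\). Since \(e\) is \'etale
on \(Z^\circ\), the map \(e\circ\widetilde\sigma_i(z,w,i)\) is a chart spray in
the variable \(w\). So \((G_\nu)\) links \(e\circ\widetilde\sigma_0(\cdot,0,0)\)
to \(e\circ\widetilde\sigma_1(\cdot,0,1)\). By \eqref{eq:lifts}, these two maps
are equivalent to \(e\circ a_0\) and \(e\circ a_1\), respectively. This proves
\eqref{eq:claim}.

By Remark~\ref{rem:image}, the closure of the image of
\(Z^\circ\times_SZ^\circ\) in \(X\times X\) is admissible.
Proposition~\ref{prop:maximal}(a) then says that \(c\) is constant on the
general curve \(\{\tau\}\times\PP^1\). This is impossible, because \(c\) is
generically finite.
\end{proof}

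\section{Rational curves on the orbifold base}\label{sec:orbifold}

\begin{proposition}\label{prop:curves}
If \(p>0\) and \(L_q\) is not pseudoeffective, then a suitable model
\(q':X'\to Y\) has a liftable family.
\end{proposition}

\begin{proof}
We first find rational curves with divisible contact orders, and then lift them
by extracting roots.

\medskip
\noindent\textbf{Step 1: the orbifold base.}
\smallskip

By flattening and resolution, choose the model, with its birational morphism
\(u:X'\to X\), to have two properties \cite[Section~1]{Campana}. First, \(q'\)
is smooth outside a simple normal crossing divisor \(\mathcal D\subset Y\).
Second, every prime divisor of \(X'\) whose image in \(Y\) has codimension at
least two is \(u\)-exceptional. For a component \(D\) of \(\mathcal D\), let
\(m_D\) be the least multiplicity in \(q'^*D\) of a component dominating \(D\).
Put
\[
\Delta=\sum_D\Bigl(1-\frac1{m_D}\Bigr)D.
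\]
Suppose that \(E\subset X'\) dominates \(D\) and has multiplicity \(m\). The
pullback of a local generator of \(K_Y\) vanishes along \(E\) to order at least
\(m-1\geqslant m(1-1/m_D)\). With the second property of the model, this shows
that
\[
L_q-u_*q'^*(K_Y+\Delta)
\]
is \(\mathbb Q\)-linearly equivalent to an effective divisor. Hence
\(K_Y+\Delta\) is not pseudoeffective.

There is a closed set \(\Sigma\subset Y\) of codimension at least two with the
following property. Every point of \(\mathcal D\setminus\Sigma\) lies on only
one component \(D\), and has a preimage near which
\begin{equation}\label{eq:normalform}
q'(x_1,\ldots,x_n)=(x_1^{m_D},x_2,\ldots,x_p),\qquad D=\{y_1=0\},
\end{equation}
in suitable local coordinates. For this, take general points of a component of
multiplicity \(m_D\).

\medskip
\noindent\textbf{Step 2: curves with divisible contact orders.}
\smallskip

The pair \((Y,\Delta)\) is klt. By \cite[Corollary~1.3.3]{BCHM}, there is a
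birational contraction \(Y\dashrightarrow Y_1\) such that \(Y_1\), with the
transform of \(\Delta\), is a Mori fibre space. Outside a closed set
\(\Sigma_1\) of codimension at least two, \(Y_1\) is an open subset of
\(Y\setminus\Sigma\). Let \(F\) be a general fibre, and let \(\Delta_F\) be the
restriction of the transform of \(\Delta\). Then \((F,\Delta_F)\) is klt,
\[
H=-(K_F+\Delta_F)
\]
is ample, and \(F\cap\Sigma_1\) has codimension at least two in \(F\). The
fractional part of \(H\) is \(\sum_DD|_F/m_D\).

Let \(V\) be the projective orbifold cone
\[
V=\operatorname{Proj}\Bigl(\bigoplus_{j\geqslant0}
H^0(F,\lfloor jH\rfloor)\Bigr)[s],\qquad\deg s=1.
\]
We use its standard properties \cite{KollarSeifert}. It is klt, and
\(-K_V\sim_{\mathbb Q}2V_\infty\), where \(V_\infty=\{s=0\}\) is ample. Thus
\(V\) is a klt Fano variety. Away from the vertex it projects to \(F\) with
one-dimensional fibres, and the pullback of \(D|_F\) is divisible by \(m_D\).

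By Theorem~\ref{thm:free}, the smooth locus of \(V\) contains a very free
rational curve. A general deformation of it passes through a general point and
is not contained in a fibre of the projection. It also avoids the vertex and the
preimage of \(\Sigma_1\), which have codimension at least two
\cite[II.3.7]{KollarBook}. Its projection is a nonconstant map
\(\PP^1\to Y\setminus\Sigma\) whose image is not contained in \(\mathcal D\),
and which meets each \(D\) only with multiplicities divisible by \(m_D\).

Such curves therefore pass through a general point of a general fibre \(F\). The
conditions just listed are constructible on each of the countably many
components of \(\operatorname{Mor}(\PP^1,Y)\). Hence there is a dominant family
\(c:S\times\PP^1\to Y\) of such curves, with \(S\) smooth and irreducible.
Cutting \(S\) by general hyperplanes, we may assume that \(\dim S=p-1\).

\medskip
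\noindent\textbf{Step 3: local lifts.}
\smallskip

Consider a general point of a prime divisor of \(S\times\PP^1\) dominating
\(S\), with local equation \(h=0\). If its image is outside \(\mathcal D\), then
\(q'\) is a submersion over it and \(c\) lifts locally. If its image lies on
\(D\), then \(c^*y_1\) is a unit times a power of \(h^{m_D}\). It therefore has
a holomorphic \(m_D\)-th root, and \eqref{eq:normalform} gives a local lift. In
both cases the coordinates \(x_{p+1},\ldots,x_n\) of the lift may be taken to be
arbitrary small constants. Since \(c\) is dominant, a general choice gives a
lift whose image meets \(U\).
\end{proof}

\section{The dichotomy and its applications}\label{sec:proofs}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Let \(q\) be the fibration of Proposition~\ref{prop:maximal}. Since \(X\) is not
Oka, Proposition~\ref{prop:point} gives \(\dim Y>0\). Assertion (i) is
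Lemma~\ref{lem:abelian}. Assertion (ii) follows from
Propositions~\ref{prop:lifting} and~\ref{prop:curves}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that \(X\) is not Oka, and take \(q\) from Theorem~\ref{thm:dichotomy}.
Since \(X\) is covered by abelian varieties, (i) gives \(0<p<n\).

Pseudoeffectivity of \(L_q\) does not depend on the smooth birational model of
\(X\). Indeed, under a birational morphism the saturated sheaf upstairs contains
the pullback of the one downstairs, and its class pushes forward to the class
downstairs. We may thus assume that \(X\) is an irreducible Calabi--Yau manifold
on which \(L_q\) is pseudoeffective.

Let \(H\) be ample. Yau's Ricci-flat metric makes \(\Omega_X^p\) a
Hermite--Einstein bundle of degree zero, which is therefore semistable. Hence
\(L_q\cdot H^{n-1}\leqslant0\). A pseudoeffective class with this property is
numerically trivial, so \(L_q\) is trivial because \(X\) is simply connected.
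We obtain a nonzero holomorphic \(p\)-form which annihilates the vectors tangent
to the general fibres of \(q\). If \(X\) is not symplectic, it has no such form.
If \(X\) has a symplectic form \(\omega\), every holomorphic \(p\)-form is a
multiple of a power of \(\omega\) \cite{Beauville}, and a nonzero power of
positive degree annihilates no nonzero vector. This contradiction shows that
the original manifold is Oka. It is holomorphically elliptic by \cite{FL}.
\end{proof}

\subsection{Fibred Calabi--Yau manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:fibred}]
Every projective K3 surface is covered by images of elliptic curves, by the
theorem of Bogomolov and Mumford \cite[Chapter~13]{Huybrechts}. This property is
birationally invariant. The manifolds in (i) are thus covered by abelian
varieties, and Theorem~\ref{thm:main} applies.

In (ii), the hypotheses and the Oka property are unchanged on passing to a
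finite \'etale cover. By the decomposition theorem \cite{Beauville}, we may
assume that \(X\) is an abelian threefold, the product of an elliptic curve and
a K3 surface, or an irreducible Calabi--Yau threefold. The first two are Oka. In
the third case Theorem~\ref{thm:main} applies if \(X\) is covered by abelian
varieties. If \(X\) maps onto a curve or a surface, the components of a general
fibre have trivial canonical bundle. They are elliptic curves, K3 surfaces or
abelian surfaces, so (i) applies to the Stein factorization.
\end{proof}

\subsection{Cyclic covers}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
For \(d=3\) the hypersurface \(X\) is an elliptic curve. For \(d\geqslant6\) it
is an irreducible Calabi--Yau manifold, and we show that it is covered by plane
cubics.

Let \([x:1]\in X\), so that \(F(x)=1\), and let \(N\subset\C^{d-1}\) be a linear
complement of \(\C x\). Consider the identity
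\[
F(x+tv)=(1+a_1t+a_2t^2+a_3t^3)^{d/3}
\]
in the variable \(t\). It imposes \(d\) polynomial equations on
\((v,a)\in N\times\C^3\cong\C^{d+1}\). They hold at the origin, so they have a
nonzero solution. For this solution \(v\ne0\), since \(v=0\) forces \(a=0\).
The plane cubic
\[
\{[sx+tv:w]:w^3=s^3+a_1s^2t+a_2st^2+a_3t^3\}
\]
lies in \(X\) and passes through \([x:1]\). Each of its components has geometric
genus at most one, and is therefore the image of an elliptic curve. By
Theorem~\ref{thm:main}, \(X\) is Oka.
\end{proof}

\end{document}
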